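\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Tfat}{T_\textnormal{fat}}
\newcommand{\Tpos}{T_\textnormal{pos}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Genus-Decreasing Mean Curvature Flow for All Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

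\begin{document}

\begin{abstract}
This paper shows that every compact surface in a complete $3$-manifold with Ricci curvature bounded below has a mean curvature flow, defined for all time, in which the genus of the regular set never increases and each singularity lowers the genus by at least the genus of its shrinker. No assumption is made about the singularities. The same sharp inequality holds for level set flow up to the fattening time and, apart from finitely many starting times, for innermost and outermost flows. A local version is also given.
\end{abstract}

\maketitle

\section{Introduction}

For a mean curvature flow $M(\cdot)$, write
\[
  g(t):=\genus(\Reg M(t)),
\]
and let $\gamma(p,t)$ be the genus of the shrinker at the spacetime point $(p,t)$. (See Section~\ref{prelim-section} for the definitions.) Thus $\gamma=0$ at regular points and at spherical and cylindrical singularities. Our main result is the following.

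\begin{theorem}\label{main-theorem}
Let $N$ be a complete Riemannian $3$-manifold with Ricci curvature bounded below, and let $M\subset N$ be a compact, smoothly embedded surface. There is a standard Brakke flow
\[
   t\in[0,\infty)\mapsto \Hh^2\llcorner M(t)
\]
starting at $M$ such that almost every time is regular, every shrinker is smooth and embedded with multiplicity one, and
\begin{equation}\label{main-inequality}
   g(b)+\sum_{a<t\le b}\ \sum_{p\in M(t)}\gamma(p,t)\le g(a)
\end{equation}
for all $0\le a<b<\infty$. In particular, $g$ is decreasing on all of $[0,\infty)$, and the genera of all the singularities add up to at most $\genus(M)$.
\end{theorem}

(Here ``decreasing'' is meant in the weak sense. The surface may be disconnected, non-orientable, or one-sided.)

The inequality is sharp: if $M\subset\RR^3$ is a compact shrinker, such as Angenent's torus, then equality holds for all $a$ and $b$. We also prove~\eqref{main-inequality} for the canonical flows associated with $M$. Let $\Tfat$ be the fattening time of $M$.

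\begin{theorem}\label{level-theorem}
For $t\le \Tfat$, the flow in Theorem~\ref{main-theorem} is the level set flow of $M$. Hence level set flow satisfies~\eqref{main-inequality} whenever $0\le a<b\le\Tfat$.
\end{theorem}

\begin{theorem}\label{outer-theorem}
Suppose that $M$ bounds a region in $N$, and let $M(\cdot)$ be the innermost or the outermost flow of $M$. Then~\eqref{main-inequality} holds for all $0\le a<b<\infty$ such that there is no singularity of positive genus at time $a$. This excludes at most $\genus(M)$ values of $a$.
\end{theorem}

Theorem~\ref{local-theorem} is a localized form of Theorems~\ref{main-theorem} and~\ref{level-theorem}.

In $\RR^3$, monotonicity of genus between times at which the surface is smooth goes back to White~\cite{W95} for level set flow and to Ilmanen~\cite{I-lectures} for innermost and outermost flows. Bamler and Kleiner~\cite{BK} showed that those two flows are smooth at almost all times. Recently, White~\cite[Theorem~1]{W26} proved that, for level set flow in $N$, the function $g$ is decreasing on $[0,\Tpos]$, singular times included. Here $\Tpos\le\Tfat$ is the time of the first singularity that is neither spherical nor cylindrical. (See~\cite[\S5]{BSW} for another proof.) Theorem~\ref{main-theorem} extends White's theorem, which we use, from $[0,\Tpos]$ to $[0,\infty)$ and makes it quantitative. Monotonicity of $g$ on $[0,\Tfat]$, which is contained in Theorem~\ref{level-theorem}, was announced in~\cite{W26} for a sequel to that paper.

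Ilmanen~\cite{I-lectures} conjectured that, in any mean curvature flow in $\RR^3$, every singularity other than a neckpinch or shrinking sphere strictly lowers the genus. For innermost and outermost flows, this follows from work of Chodosh, Choi, and Schulze~\cite{CCS} together with~\cite{BK}; see also~\cite{CDS}. In the form given by Hoffman, Mart\'in, and White~\cite[Appendix]{HMW2}, the result is that $g(b)+k\le\genus(M)$ if $b$ is a regular time preceded by $k$ such singularities. Theorem~\ref{outer-theorem} replaces their number by the sum of their genera. For the singularities at a single time $t\le\Tfat$, that sum was bounded by $\genus(M)$ in~\cite{HMW1}.

For general flows, Ilmanen's conjecture is false~\cite{HMW2}. Indeed, Chen~\cite{Chen} found a compact surface having flows whose genus increases by arbitrarily large amounts. Furthermore, White~\cite{W26} has announced an innermost flow for which $g$ is not decreasing. So after $\Tfat$ one has to choose the flow, and the usual choices need not work. Theorem~\ref{main-theorem} says that there is always a choice for which both White's monotonicity and Ilmanen's conjecture hold, the latter in a sharp form.

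The key result is Theorem~\ref{restart-theorem}: at a time $T$ with singularities of positive genus, the flow can be continued so that $g(t)=g(T)$ for a while. To prove it, we approximate $M(T)$ by smooth surfaces of genus at most $g(T)$, flow them, and take a limit. All the genus of the approximating surfaces sits in a fixed compact part of $\Reg M(T)$, which survives for a definite time. During that time no genus is available to form a singularity of positive genus. The difficulty is that the limit might have higher multiplicity. The compactness theorem of~\cite{BK} does not apply, since the initial surfaces do not converge smoothly. We show that, along some sequence of times $t\downarrow T$, the flow near each singularity of positive genus looks like a smooth expander of multiplicity one. That gives regular times arbitrarily close to $T$, and from such times the known theory takes over. The argument allows shrinkers with cylindrical ends, and it does not require uniqueness of tangent flows of positive genus.

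Section~\ref{prelim-section} collects the results that we quote, and Section~\ref{general-section} treats the genus just before a singular time. Section~\ref{capping-section} constructs the approximating surfaces. Section~\ref{expander-section} studies flows that come out of shrinkers. Section~\ref{restart-section} proves the key result. Theorems~\ref{main-theorem} and~\ref{level-theorem} are proved in Section~\ref{genus-section}, Theorem~\ref{outer-theorem} in Section~\ref{outer-section}, and the local version in Section~\ref{local-section}.

\section{Terminology and Preliminaries}\label{prelim-section}

Throughout, $N$ is as in Theorem~\ref{main-theorem}. A {\bf closed surface} is a compact, smoothly embedded surface without boundary, possibly empty.

The {\bf genus} of a surface $F$, possibly noncompact or with boundary, is half the rank of the intersection form on $H_1(F;\ZZ_2)$. For orientable surfaces this is the usual genus, summed over components; a cross-cap counts $1/2$. The genus of $F$ is the supremum of the genera of its compact subsurfaces. It is additive under disjoint union, monotone under inclusion, and unchanged by attaching disks to boundary circles. A closed surface with $n$ components has genus $n-\chi/2$.

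A {\bf standard flow} is a unit-regular, cyclic, integral Brakke flow $t\mapsto\mu(t)$, as in~\cite[Definition~2]{W26}. We write $M(t)$ for the time-$t$ slice of its spacetime support, and we often call the flow $M(\cdot)$. Let $\Theta(p,t)$ be the Gauss density. After the initial time,
\[
  M(t)=\{\Theta(\cdot,t)\ge1\},\qquad \Reg M(t)=\{\Theta(\cdot,t)=1\},
\]
and $\Sing M(t)=M(t)\setminus\Reg M(t)$. Unit regularity says that the flow is smooth, with multiplicity one, in a spacetime neighborhood of each regular point. A time $t$ is {\bf regular} if $\Sing M(t)$ is empty. A flow {\bf starts at} a closed surface if it agrees for a short time with the classical flow of that surface.

We regard $N$ as isometrically embedded in a Euclidean space. The parabolic dilation $(x,t)\mapsto(\lambda(x-p),\lambda^2t)$ is denoted by $\Dd_{p,\lambda}$. It takes flows in $N$ to flows in $\lambda(N-p)$, and $\lambda(N-p)$ converges to $T_pN=\RR^3$ as $\lambda\to\infty$.

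We use Huisken's monotonicity formula, and the resulting bounds on area ratios, freely. We also need the following facts.

\begin{theorem}\label{basic-theorem}
\leavevmode
\begin{enumerate}
\item\label{existence} Each closed surface in $N$ is the start of a standard flow defined on $[0,\infty)$. On a bounded time interval, all the flows that start in a given compact set remain in a fixed compact set.
\item\label{compactness} A sequence of standard flows with locally bounded areas has a subsequence that converges to a standard flow. (The ambient metrics may vary, provided they converge smoothly.) After the initial time, Gauss density is upper semicontinuous jointly in the point and the flow, and the convergence is smooth near regular points of the limit.
\item\label{initial} Suppose that standard flows $S_i(\cdot)$ start at closed surfaces of bounded area, and that those surfaces all coincide with a fixed surface $S$ in an open set $U$. Then each compact subset of $U$ has a neighborhood in which, for some $\eps>0$, the $S_i(t)$, $0\le t\le\eps$, are smooth normal graphs over $S$. The number $\eps$ and the bounds on the derivatives are independent of $i$.
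\item\label{gap} Let $d_1$ be the entropy of the cylinder. There is a $\delta\in(d_1,2)$ such that, at any point of a standard flow with $1\le\Theta<\delta$, each shrinker is a plane, sphere, or cylinder of multiplicity one. The singular points with $\Theta<\delta$ form a set of parabolic Hausdorff dimension at most $1$.
\end{enumerate}
\end{theorem}

For~\eqref{existence} and~\eqref{compactness}, see \cite{I-elliptic,W05,W09} and~\cite[Theorem~4]{W26}. Assertion~\eqref{initial} is pseudolocality; see~\cite{INS} or the Initial Regularity Theorem in~\cite[\S2]{HMW1}. For~\eqref{gap}, see \cite[Corollary~1.2]{BW17}, \cite[Appendix]{W26}, and~\cite{W97}.

We call a spacetime point {\bf generic} if $\Theta<\delta$ there, and {\bf nongeneric} otherwise. The nongeneric points form a closed set. By Assertion~\eqref{gap}, in an interval with only finitely many nongeneric points, almost every time is regular. Likewise, if there are only finitely many nongeneric points at time $t$, then $\Hh^2(\Sing M(t))=0$, so the area ratio bounds give
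\begin{equation}\label{measure}
  \mu(t)=\Hh^2\llcorner\Reg M(t)=\Hh^2\llcorner M(t).
\end{equation}

\begin{definition}\label{tame-definition}
A shrinker in $\RR^3$ is {\bf tame} if it is smooth, connected, and properly embedded, with multiplicity one and finitely many ends, and if each end is smoothly asymptotic either to the cone over a smooth simple closed curve in $\Ss^2$ or to a round half-cylinder about a ray from $0$. These cones and rays are required to be disjoint except at $0$.

If all the shrinkers at $(p,t)$ are tame, $\gamma(p,t)$ is the least of their genera.
\end{definition}

(The shrinkers at a point in fact have the same genus, cf.~\cite[Appendix]{HMW1}, but we do not use that.) By Brendle's theorem~\cite{Br}, a point whose shrinkers are tame is nongeneric if and only if $\gamma\ge1$.

\begin{theorem}\label{white-theorem}
Let $M(\cdot)$ be a standard flow on $[0,\infty)$ starting at a closed surface, and let $T\le\infty$ be the first time at which there is a nongeneric point.
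\begin{enumerate}
\item\label{white-monotone} For $t\le T$, the flow is the level set flow of $M(0)$, and $g(t)$ is decreasing.
\item\label{white-tame} If $T<\infty$, every shrinker at time $T$ is tame.
\item\label{canonical} Suppose that $T<\infty$ and that points $y_k\in\Reg M(T)$ converge to a generic point of $\Sing M(T)$. Then $h_k:=|H(y_k)|\to\infty$, and a subsequence of $h_k(M(T)-y_k)$ converges smoothly to a compact convex surface, a bowl soliton, or a cylinder.
\end{enumerate}
\end{theorem}

Assertion~\eqref{white-monotone} is \cite[Theorems~1 and~23]{W26}. Assertion~\eqref{white-tame} is \cite[Theorems~1.2 and~1.10]{BK}, which builds on~\cite{Wang}; see also~\cite[Theorem~25]{W26}. (Connectedness holds because any two properly embedded shrinkers intersect.) Assertion~\eqref{canonical} is \cite[Corollary~1.18]{CHHW}, as stated in~\cite[Theorem~3]{W26}.

Let $K\subset N$ be a closed region bounded by a closed surface, and let $K(t)$ be its level set flow. The {\bf outermost flow} is the boundary of the spacetime track of $K(\cdot)$. The {\bf innermost flow} is the outermost flow for $\overline{N\setminus K}$.

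\begin{theorem}[{\cite[Theorems~1.1, 1.2, 1.8, 1.10, and \S7]{BK}}]\label{bk-theorem}
The outermost flow $M(\cdot)$ is a standard flow starting at $\partial K$, with $\mu(t)=\Hh^2\llcorner M(t)$. Its shrinkers are tame, and almost every time is regular. At regular times, $K(t)$ is a smooth region with boundary $M(t)$, and the restriction of $g$ to the regular times is decreasing. For $t\le\Tfat$, the outermost flow is the level set flow of $\partial K$.
\end{theorem}

The papers~\cite{BK} and~\cite{CHHW} are written for Euclidean space, and their authors note that the proofs carry over to Riemannian manifolds. Following~\cite{W26,HMW1}, we quote them in that generality. When $N=\RR^3$, no such extension is involved.

\section{Generalities}\label{general-section}

The following simple lemma combines~\cite[Lemma~5]{W26} with an observation in~\cite[\S2]{HMW1}. For an open set $W\subset N$, let
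\[
   g_W(t):=\genus(W\cap\Reg M(t)).
\]

\begin{lemma}\label{cost-lemma}
If all the shrinkers of a standard flow at time $T$ are tame, then
\[
   g_W(T)+\sum_{p\in W\cap M(T)}\gamma(p,T)\le\liminf_{t\uparrow T}g_W(t).
\]
\end{lemma}

\begin{proof}
Let $A$ be a compact subsurface of $W\cap\Reg M(T)$, and let $p_1,\dots,p_m$ be distinct points of $W\cap\Sing M(T)$. Choose $t_k\uparrow T$ realizing the lower limit. Along a subsequence, $(T-t_k)^{-1/2}(M(t_k)-p_j)$ converges smoothly to a shrinker $\Sigma_j$ for each $j$. Choose a compact subsurface $A_j\subset\Sigma_j$ of genus at least $\gamma(p_j,T)$. For large $k$, the surface $W\cap\Reg M(t_k)$ contains a copy of $A$ close to $A$ and a copy of each $A_j$ close to $p_j$. These copies are disjoint, so
\[
  g_W(t_k)\ge\genus(A)+\sum_j\gamma(p_j,T).
\]
Now take the supremum over $A$ and over the finite sets of points.
\end{proof}

Together with Theorem~\ref{white-theorem}, this gives:

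\begin{corollary}\label{cost-corollary}
If $T<\infty$ in Theorem~\ref{white-theorem}, then~\eqref{main-inequality} holds for $0\le a<b\le T$. In particular, there are only finitely many nongeneric points at time $T$, and
\[
   g(T)\le g(0)-1.
\]
\end{corollary}

\section{Capping Off the Singular Set}\label{capping-section}

In this section we cut along necks, as in mean curvature flow with surgery~\cite{HS,HK}. Only the area and the genus of the result need to be controlled.

\begin{theorem}\label{capping-theorem}
Let $M(\cdot)$ and $T<\infty$ be as in Theorem~\ref{white-theorem}, and let $Z=\Sing M(T)$. For small $\eps>0$, there are closed surfaces $S_\eps$ such that
\begin{enumerate}
\item $S_\eps$ coincides with $M(T)$ outside $U_\eps:=\{\dist(\cdot,Z)<3\eps\}$,
\item $\area(S_\eps\cap U_\eps)\to0$ as $\eps\to0$, and
\item $\genus(S_\eps)\le g(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
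Let $F=\Reg M(T)$, let $h=|H|$ on $F$, and let $P\subset Z$ be the finite set of nongeneric points.

Fix a small $\eta>0$. Call $x\in F$ a {\bf neck point} if $h(x)>1/\eta$ and if, in normal coordinates at $x$ dilated by $h(x)$, the part of $M(T)$ in $B(0,100)$ consists of regular points and is a graph of $C^2$ norm less than $\eta$ over a cylinder of radius~$1$. For such $x$, let $B_x=B(x,5/h(x))$. The plane through $x$ perpendicular to the axis contains a disk $D_x\subset B_x$ that meets $M(T)$ exactly in the circle $c_x:=\partial D_x$. We have
\begin{equation}\label{neck-bounds}
  \area(D_x)\le\area(F\cap B_x),\qquad \dist(x,Z)\ge 100/h(x).
\end{equation}

Choose a maximal set $X$ of neck points for which the balls $B_x$ are disjoint. These balls form a locally finite family in $N\setminus Z$. Indeed, by~\eqref{neck-bounds}, those that meet a given compact subset of $N\setminus Z$ have centers in a compact subset of $F$, so their radii are bounded below.

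If $y$ is any neck point, then $B_y$ meets $B_x$ for some $x\in X$. One of the points $x,y$ then lies well inside the neck of the other, so $h(x)/h(y)$ is close to $1$ and the two axes are nearly parallel. Therefore
\begin{equation}\label{cross-section}
  \text{the neck about $y$ has some $c_x$, $x\in X$, as a cross-section.}
\end{equation}
Call the components of $F\setminus\bigcup_{x\in X}c_x$ {\bf pieces}.

\begin{claim}\label{piece-claim}
No piece has a point of $Z\setminus P$ in its closure.
\end{claim}

\begin{proof}[Proof of claim]
Suppose that points $y_k$ of a piece $Q$ converge to a point of $Z\setminus P$. By Theorem~\ref{white-theorem}\eqref{canonical}, we may assume that $h(y_k)(M(T)-y_k)$ converges smoothly to a compact surface, a bowl, or a cylinder. In the first case, the component of $F$ containing $y_k$ has diameter $O(1/h(y_k))$. In the second case, we apply~\eqref{cross-section} to a neck corresponding to a fixed, distant part of the bowl. This shows that $y_k$ lies in a disk in $F$ of diameter $O(1/h(y_k))$ bounded by one of the $c_x$. In the third case, for the same reason, $y_k$ lies in an annulus of diameter $O(1/h(y_k))$ bounded by two of the $c_x$. Thus in each case $Q$ has diameter $O(1/h(y_k))$. That is absurd, since $h(y_k)\to\infty$.
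\end{proof}

Only finitely many pieces contain a point at distance $\ge\eps$ from $Z$. Let $F_\eps$ be the union of their closures in $F$. By the claim, $F_\eps$ is a surface with boundary, properly embedded in $N\setminus P$. Each boundary component is a circle $c_x$ adjacent to a discarded piece, so $\dist(x,Z)\le\eps$ and $B_x\subset U_\eps$. Attach $D_x$ to each such circle, and round the corner within $B_x$. The result is a smooth surface $F'$ without boundary, properly embedded in $N\setminus P$, and
\[
  \genus(F')=\genus(F_\eps)\le g(T),\qquad
  \area(F'\cap U_\eps)\le3\area(F\cap U_\eps).
\]
Since $F$ has finite area, the last quantity tends to $0$ with $\eps$.

It remains to modify $F'$ near each $p\in P$. By the coarea formula and Sard's theorem, there is an $r<\eps$ such that $F'$ meets $\partial B(p,r)$ transversely in a finite union $\Gamma$ of circles with
\[
   r\length(\Gamma)<\eps.
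\]
Disjoint circles in a sphere bound disjoint disks in the ball; let $E$ be such a system of disks for $\Gamma$. Working in normal coordinates at $p$, replace $F'\cap B(p,r)$ by
\[
   \{sx: x\in\Gamma,\ \sigma\le s\le1\}\cup\sigma E.
\]
This is again a union of disjoint disks bounded by $\Gamma$, and its area is less than $\eps$ if $\sigma$ is small. The replacement does not increase genus. Rounding the corners gives~$S_\eps$.
\end{proof}

\section{Flows Coming Out of Shrinkers}\label{expander-section}

Let $\Sigma$ be a tame shrinker, and let $\Ff(\Sigma)$ be the set of standard flows in $\RR^3$, defined for all $t\in\RR$, that equal $|t|^{1/2}\Sigma$ for $t<0$. These flows have uniformly bounded area ratios, so $\Ff(\Sigma)$ is compact. It is also invariant under parabolic dilations about the origin. In this section, $c$ denotes constants that depend only on $\Sigma$.

For $t>0$, the failure of a flow to be self-expanding is measured by
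\[
   V:=H-\frac{x^\perp}{2t},
\]
where $H$ is the mean curvature vector. We will show that $V$ is small on average. The idea of using a forward monotonicity formula for this is due to Ilmanen~\cite{I-lectures}, and it was developed for flows out of cones by Deruelle and Schulze~\cite{DS} and by Bernstein and Wang~\cite{BW22}. We need a version that applies to approximating flows, and we prove it directly.

\begin{lemma}\label{far-lemma}
There is an $R_0$ such that each flow $M'(\cdot)$ in $\Ff(\Sigma)$ has the following properties.
\begin{enumerate}
\item\label{far-density} $\Theta(x,0)\le d_1$ for all $x\ne0$.
\item\label{far-decay} All points of the flow in $\Omega:=\{t>0,\ |x|\ge R_0t^{1/2}\}$ are regular, and at such points
\[
   |x^\perp|\le \frac{ct}{|x|},\qquad |V|\le c\,t^{-1/2}e^{-|x|^2/4t}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the union of $\{0\}$ and the cones in Definition~\ref{tame-definition}, and let $L$ be the union of the rays. For $x\ne0$, the description of the ends shows that $\Theta(x,0)$ is $1$ on $C$, is $d_1$ on $L$, and is $0$ elsewhere. This proves~\eqref{far-density}.

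By the area ratio bounds, the measure $\mu'(0)$ gives no mass to $L$. Thus if $r=\dist(y,C)$, the quantity
\[
   \int(r^2-|x-y|^2-4t)_+^4\,d\mu'(t)
\]
vanishes at $t=0$. It is decreasing in $t$ by Brakke's inequality, so
\begin{equation}\label{near-cone}
   M'(t)\subset\{\dist(\cdot,C)\le2t^{1/2}\}\qquad(t>0).
\end{equation}
Every flow in $\Ff(\Sigma)$ is regular along $(C\cap\Ss^2)\times\{0\}$. By compactness and Theorem~\ref{basic-theorem}\eqref{compactness}, these flows are all regular, with uniform estimates, in one spacetime neighborhood of that set. Moreover, $x^\perp=0$ on $C$. In view of~\eqref{near-cone}, if $R_0$ is large, then each $x\in M'(t)$ with $|x|=1$ and $0<t\le R_0^{-2}$ is regular, with $|A|\le c$ and $|x^\perp|\le ct$. By dilation invariance, the flow is regular throughout $\Omega$, and there
\[
   |A|\le \frac c{|x|},\qquad |x^\perp|\le\frac{ct}{|x|}.
\]
Increase $R_0$ so that $|A|^2\le1/(8t)$ in $\Omega$.

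Let $\nu$ be a local unit normal, and set
\[
   u=2t\,V\cdot\nu=(2tH-x)\cdot\nu,\qquad w=t^{1/2}e^{-|x|^2/4t}.
\]
In $\Omega$ we have $|u|\le ct/|x|$, and the usual evolution equations give
\[
  (\partial_t-\Delta)u=|A|^2u,\qquad
  (\partial_t-\Delta)w=\Bigl(\frac3{2t}+\frac{|x^\perp|^2}{4t^2}\Bigr)w\ge|A|^2w.
\]
Choose $c_1=c_1(\Sigma)$ so that $|u|\le c_1w$ where $|x|=R_0t^{1/2}$, and let
\[
   z=t^{-1/4}(|u|-c_1w).
\]
Then $z\le ct^{3/4}/|x|\le ct^{1/4}/R_0$ in $\Omega$. So if $z$ were positive somewhere at a time $t_1$, it would attain a positive maximum on the part of the flow in $\Omega\cap\{t\le t_1\}$, at a point with $|x|>R_0t^{1/2}$. At that point $u\ne0$, and
\[
   0\le(\partial_t-\Delta)z\le\Bigl(|A|^2-\frac1{4t}\Bigr)z<0.
\]
This contradiction shows that $|u|\le c_1w$, which is the bound on $V$.
\end{proof}

For a flow $S(\cdot)$ in $\lambda(N-p)$ with measures $\mu(t)$, define $V$ as above, with $H$ the mean curvature vector in $\lambda(N-p)$ and $x^\perp$ the Euclidean normal component. Let
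\[
   E(S,R,t):=\int_{B(0,Rt^{1/2})}|V|^2\,d\mu(t).
\]
This quantity is invariant under parabolic dilation.

\begin{lemma}\label{average-lemma}
Suppose that $\lambda_k\to\infty$, and that standard flows $S_k(\cdot)$ in $\lambda_k(N-p)$ converge for $t>0$ to a flow in $\Ff(\Sigma)$. Then for $R\ge R_0$ and $s>1$,
\[
   \limsup_{k\to\infty}\int_1^sE(S_k,R,t)\,\frac{dt}t\le C(\Sigma,R)+\frac cR\log s.
\]
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be a smooth function equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$, with $|\phi'|\le2/R$. Put
\[
   \psi=\phi(t^{-1/2}|x|),\qquad \rho=t^{-1}e^{|x|^2/4t},\qquad Y=\frac x{2t}.
\]
Then $\nabla\rho=\rho Y$, $\partial_t\rho=-(t^{-1}+|Y|^2)\rho$, and $\partial_t\psi=-Y\cdot\nabla\psi$. So the integrand in Brakke's inequality for the test function $\psi\rho$ is
\[
  \rho\bigl(-\psi|H|^2+\psi\,Y\cdot H+\nabla\psi\cdot H-\psi t^{-1}-\psi|Y|^2-\nabla\psi\cdot Y\bigr).
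\]
The Euclidean mean curvature differs from $H$ by $O(1/\lambda_k)$. Hence the first variation formula for the vectorfield $\psi\rho Y$ gives
\[
  \int\rho\bigl(\psi t^{-1}+\psi|Y^T|^2+\nabla\psi\cdot Y^T+\psi\,Y\cdot H\bigr)\,d\mu_k(t)=o(1),
\]
uniformly for almost all $t\in[1,s]$. Since $H$ is perpendicular to the surface, the two integrands add up to $\rho(-\psi|V|^2+\nabla\psi\cdot V)$. Therefore
\begin{equation}\label{forward}
  \int_1^s\!\!\int\psi\rho|V|^2\,d\mu_k\,dt
  \le\int\psi\rho\,d\mu_k(1)+\int_1^s\!\!\int\rho\,\nabla\psi\cdot V\,d\mu_k\,dt+o(1).
\end{equation}
The left side is at least $\int_1^sE(S_k,R,t)\,dt/t$. The first term on the right has limit at most $C(\Sigma,R)$. The support of $\nabla\psi$ lies in $\Omega$, where the convergence is smooth, so the second term converges to the same expression for the limit flow. For that flow, Lemma~\ref{far-lemma} gives
\[
  \rho\,|\nabla\psi\cdot V|\le\rho\,\frac2{Rt^{1/2}}\,\frac{|x^\perp|}{|x|}\,|V|\le\frac c{R^3t^2},
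\]
and the area in $B(0,2Rt^{1/2})$ is at most $cR^2t$. Integrating in $t$ proves the lemma.
\end{proof}

The next lemma is due to Ilmanen~\cite[\S4]{I-sing}. He treats $\kappa=-1/2$, but the value of $\kappa$ plays no role, as we recall in the proof.

\begin{lemma}\label{ilmanen-lemma}
Let $\kappa\in\RR$ and $\lambda_j\to\infty$. Let $F_j\subset\lambda_j(N-p)$ be closed surfaces of bounded genus whose area measures converge to a Radon measure $\mu$. Suppose that
\[
   \int_{F_j\cap B(0,r)}|H-\kappa x^\perp|^2\to0\qquad\text{for each $r$.}
\]
Then $\mu$ is given by a smooth, properly embedded surface in $\RR^3$ satisfying $H=\kappa x^\perp$, with a constant integer multiplicity on each component.
\end{lemma}

\begin{proof}
The areas and the integrals of $|H|^2$ are locally bounded, and hence so are the area ratios. By the local Gauss--Bonnet estimate \cite[Theorem~3]{I-sing}, the integrals of $|A|^2$ are locally bounded. After passing to a subsequence, there is a locally finite set $Q$ such that each point outside $Q$ has a neighborhood in which $\int|A|^2$ is small. In a smaller ball, by Simon's lemma \cite[Theorem~10 and Corollary~11]{I-sing}, $F_j$ is a union of boundedly many disjoint disks with area ratios close to $1$. Each disk subconverges to an integral varifold with $H=\kappa x^\perp$, which is smooth by Allard's theorem. The limits do not cross, so by the strong maximum principle they are disjoint or equal. This proves the assertion outside $Q$.

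The limit surface is minimal for the metric $e^{\kappa|x|^2/2}\delta_{ij}$, and it has finite area and finite total curvature near each $q\in Q$. So it extends across $q$ as a finite union of branched minimal disks. Because it is embedded away from $q$, that union is a single smooth disk, as in~\cite[Theorem~2]{I-sing}.
\end{proof}

\section{Restarting the Flow}\label{restart-section}

\begin{theorem}\label{restart-theorem}
Let $M(\cdot)$ and $T<\infty$ be as in Theorem~\ref{white-theorem}. There are an $\eps>0$ and a standard flow on $[0,\infty)$, equal to $M(\cdot)$ on $[0,T]$, that has no nongeneric points at times in $(T,T+\eps]$ and that satisfies
\[
   g(t)=g(T)\qquad\text{for all $t\in[T,T+\eps]$.}
\]
\end{theorem}

\begin{proof}
Translate time so that $T=0$. Let $G=g(0)$, and let $P$ be the set of nongeneric points at time $0$. Both $G$ and $P$ are finite by Corollary~\ref{cost-corollary}.

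Take surfaces $S_i$ from Theorem~\ref{capping-theorem}, with parameters tending to $0$, and let $S_i(\cdot)$ be standard flows starting at them. After passing to a subsequence, these converge to a flow on $[0,\infty)$ that is standard for $t>0$. Its initial measure is $\Hh^2\llcorner\Reg M(0)$, which is $\mu(0)$ by~\eqref{measure}. So we may follow the given flow until time $0$ and the limit flow afterwards. From now on, $M(\cdot)$ denotes the resulting cyclic, integral Brakke flow. The densities at times $t\le0$ have not changed. By Theorem~\ref{basic-theorem}\eqref{initial}, the flow is smooth near each point of $\Reg M(0)\times\{0\}$. Thus it is unit regular, and hence standard.

Choose a compact subsurface of $\Reg M(0)$ of genus $G$. By Theorem~\ref{basic-theorem}\eqref{initial}, there is an $\eps>0$ such that, for large $i$ and for $0\le t\le\eps$, both $\Reg S_i(t)$ and $\Reg M(t)$ contain a copy of it. Hence
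\begin{equation}\label{persist}
   \genus(\Reg S_i(t))\ge G\quad\text{and}\quad g(t)\ge G\qquad(0\le t\le\eps).
\end{equation}

\begin{claim}\label{approx-claim}
For large $i$, the flow $S_i(\cdot)$ has no nongeneric points up to time $\eps$, and $\genus(\Reg S_i(t))\le G$ for $0\le t\le\eps$.
\end{claim}

\begin{proof}[Proof of claim]
By Corollary~\ref{cost-corollary}, the genus at the first time with a nongeneric point is at most $\genus(S_i)-1\le G-1$. By~\eqref{persist}, that time is greater than $\eps$. Now apply Theorem~\ref{white-theorem}\eqref{white-monotone}.
\end{proof}

By Theorem~\ref{white-theorem}\eqref{white-tame}, if $p\in P$ and $\lambda_k\to\infty$, then a subsequence of $\Dd_{p,\lambda_k}M$ converges to a flow in $\Ff(\Sigma)$ for some tame shrinker $\Sigma$.

\begin{claim}\label{paraboloid-claim}
There is a $\Lambda<\infty$ such that every nongeneric point $(x,t)$ of $M(\cdot)$ with $0<t<1/\Lambda$ satisfies $\dist(x,P)\le\Lambda t^{1/2}$.
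\end{claim}

\begin{proof}[Proof of claim]
Otherwise there are nongeneric points $(x_k,t_k)$ with $t_k\downarrow0$ and $t_k/\dist(x_k,P)^2\to0$. Since the nongeneric set is closed, we may assume that $x_k\to p\in P$. Dilate about $(p,0)$ by $1/|x_k-p|$, and pass to a limit. We get a flow in some $\Ff(\Sigma)$ and a point $x$ with $|x|=1$ and $\Theta(x,0)\ge\delta>d_1$. This contradicts Lemma~\ref{far-lemma}\eqref{far-density}.
\end{proof}

\begin{claim}\label{regular-claim}
The flow $M(\cdot)$ has positive regular times arbitrarily close to $0$.
\end{claim}

\begin{proof}[Proof of claim]
Choose $\lambda_k\to\infty$ so that, for each $p\in P$, the flows $\Dd_{p,\lambda_k}M$ converge to a flow $M'_p\in\Ff(\Sigma_p)$. After replacing the $S_i(\cdot)$ by a sufficiently sparse subsequence, we may assume that $\Dd_{p,\lambda_k}S_k$ also converges to $M'_p$ for $t>0$.

Let $j$ be a positive integer. Apply Lemma~\ref{average-lemma} with $s=4^n$, choosing first $R\ge j$ and then $n$ large. For all large $k$, we get
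\[
   \sum_{p\in P}\int_1^{4^n}E(\Dd_{p,\lambda_k}S_k,\,j,\,t)\,\frac{dt}t<\frac nj.
\]
So there is an $l=l(j)\in\{0,\dots,n-1\}$ such that, for infinitely many $k$, the interval $[4^l,4^{l+1}]$ contributes less than $1/j$. Choose such a $k=k(j)$, and set
\[
   \sigma_j=2^{-l}\lambda_k,\qquad S_{p,j}=\Dd_{p,\sigma_j}S_k.
\]
By taking $k(j)$ large, we can make $\sigma_j\ge j$, and we can make both $S_{p,j}$ and $\Dd_{p,\sigma_j}M$ as close as we like, for $t>0$, to the dilate of $M'_p$ by $2^{-l}$. Those dilates lie in the compact set $\Ff(\Sigma_p)$. Thus, after passing to a subsequence, $S_{p,j}$ and $\Dd_{p,\sigma_j}M$ converge for $t>0$ to the same flow $M''_p\in\Ff(\Sigma_p)$, and
\[
   \sum_{p\in P}\int_1^4E(S_{p,j},\,j,\,t)\,\frac{dt}t\to0.
\]
Along a further subsequence, the integrands tend to $0$ almost everywhere. By Claim~\ref{approx-claim}, we can choose such a time $t_0\in(1,4)$ that is regular for all the $S_{p,j}$ with $j$ large, and the surfaces $S_{p,j}(t_0)$ have genus at most $G$.

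By Lemma~\ref{ilmanen-lemma}, the measure of $M''_p$ at time $t_0$ is given by a smooth, properly embedded surface (possibly empty) satisfying $H=x^\perp/(2t_0)$, with a constant multiplicity on each component. No component is compact, since at a point farthest from the origin $H$ would point toward the origin. Thus every component meets $\{|x|>R_0t_0^{1/2}\}$, where the multiplicity is one by Lemma~\ref{far-lemma}\eqref{far-decay}. So the multiplicity is one everywhere.

The Gaussian areas of such a surface at small scales, with centers in a compact set, are at most $1+o(1)$. By Huisken's monotonicity formula, there is therefore a nondegenerate compact interval $J\subset(t_0,4)$ such that each $M''_p$ has density less than $\delta$ on $\overline{B(0,3\Lambda)}\times J$. By upper semicontinuity, the same is true of $\Dd_{p,\sigma_j}M$ for large $j$. Together with Claim~\ref{paraboloid-claim}, this shows that $M(\cdot)$ has no nongeneric points at all at the times in $\sigma_j^{-2}J$. Almost all of those times are regular.
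\end{proof}

Now let $a\in(0,\eps)$ be a regular time of $M(\cdot)$. The $S_i(a)$ converge smoothly to $M(a)$, so $g(a)\le G$ by Claim~\ref{approx-claim}. On $[a,\infty)$, the flow $M(\cdot)$ is a standard flow starting at a closed surface. So the proof of Claim~\ref{approx-claim} applies to it: there are no nongeneric points at times in $[a,\eps]$, and $g\le G$ on that interval. By~\eqref{persist}, $g=G$ there. By Claim~\ref{regular-claim}, we can let $a$ tend to $0$.
\end{proof}

\section{Genus}\label{genus-section}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
Suppose we have a standard flow on $[0,\infty)$ starting at $M$, and a regular time $a_k$, such that on $[0,a_k]$ all shrinkers are tame and~\eqref{main-inequality} holds for all pairs of times. To begin, we take $a_0=0$ and any standard flow starting at $M$.

If there are no nongeneric points after time $a_k$, then those properties hold on $[0,\infty)$ by Theorem~\ref{white-theorem}, and we stop. (Note that the inequalities~\eqref{main-inequality} for adjacent intervals can be added.) Otherwise, let $T$ be the first time after $a_k$ with a nongeneric point. Apply Theorem~\ref{restart-theorem} to the flow on $[a_k,\infty)$, and let $a_{k+1}\in(T,T+\eps)$ be a regular time of the new flow. Inequality~\eqref{main-inequality} holds in $[a_k,T]$ by Corollary~\ref{cost-corollary}, and it holds with equality in $[T,a_{k+1}]$. So the new flow has the required properties on $[0,a_{k+1}]$, and
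\[
   g(a_{k+1})=g(T)\le g(a_k)-1.
\]

Thus the process stops after at most $\genus(M)$ restarts. The final flow has only finitely many nongeneric points, so almost every time is regular and~\eqref{measure} holds for all~$t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{level-theorem}]
Let $L(\cdot)$ be the level set flow of $M$. For $t\le\Tfat$, the measures $\Hh^2\llcorner L(t)$ form a standard flow with support $L(\cdot)$, and almost every time is regular. If $M$ bounds a region, this is part of Theorem~\ref{bk-theorem}. Otherwise, apply that theorem in the double cover obtained by cutting two copies of $N$ along $M$ and regluing them crosswise. There the preimage of $M$ bounds a region, and its level set flow is the preimage of $L(\cdot)$.

By the avoidance principle, $M(t)\subset L(t)$ for all $t$. Let $T>0$ be the supremum of the times $t\le\Tfat$ such that the two flows agree on $[0,t]$. If $T<\infty$, they also agree at time $T$, since Gauss densities depend only on earlier times.

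Suppose that $T<\Tfat$. Choose $b\in(T,\Tfat)$ so that $M(\cdot)$ has no nongeneric points at times in $(T,b]$. Let $t_i\downarrow T$ be regular times for both flows. Then $L(t_i)$ is the disjoint union of $M(t_i)$ and a closed surface $X_i$. Since
\[
  \area(L(t_i))\le\area(L(T))=\area(\Reg M(T))\le\liminf_{k\to\infty}\area(M(t_k)),
\]
the area of $X_i$ tends to $0$.

Disjoint compact sets evolve independently, and remain disjoint, under level set flow. So by Theorem~\ref{white-theorem}\eqref{white-monotone}, for $t\in[t_i,b]$ the set $L(t)$ is the disjoint union of $M(t)$ and the level set flow $X_i(t)$ of $X_i$. In particular, $X_i(\cdot)$ is the support of an integral Brakke flow. By the monotonicity formula, if $X_i(t)$ is nonempty, then $\area(X_i)\ge c(t-t_i)$, with $c>0$ independent of $i$. Thus for each $t\in(T,b]$, the set $X_i(t)$ is empty for large $i$, and so $L(t)=M(t)$. This contradicts the choice of $T$.
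\end{proof}

\section{Innermost and Outermost Flows}\label{outer-section}

It suffices to prove Theorem~\ref{outer-theorem} for the outermost flow $M(\cdot)$ of a region $K$. As in~\cite{CCS}, we compare it with flows that lie on one side of it. Here those flows are obtained by adding a ball to the region just before each singularity.

\begin{lemma}\label{ball-lemma}
Let $K$ be a region bounded by a closed surface, and let $B$ be a closed ball whose boundary is transverse to $\partial K$. If $B\cap\partial K$ is nonempty and connected and has genus $\gamma$, then
\[
   \genus(\partial(K\cup B))\le\genus(\partial K)-\gamma.
\]
\end{lemma}

\begin{proof}
Let $n$ be the number of boundary circles of $B\cap\partial K$. If $n=0$, a component of genus $\gamma$ is deleted or replaced by a sphere. If $n>0$, a connected surface with Euler characteristic $2-2\gamma-n$ is replaced by $f\ge1$ domains in $\partial B$ with the same boundary. Their total Euler characteristic is $2f-n$. So $\chi$ increases by $2(f-1+\gamma)$, while the number of components increases by at most $f-1$.
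\end{proof}

Let $g(T-)$ and $g(T+)$ denote the one-sided limits of $g$ along regular times. They exist by Theorem~\ref{bk-theorem}.

\begin{theorem}\label{jump-theorem}
For the outermost flow, and for every $T>0$,
\[
   g(T+)+\sum_{p\in M(T)}\gamma(p,T)\le g(T-).
\]
\end{theorem}

\begin{proof}
Let $p_1,\dots,p_m$ be distinct points of $\Sing M(T)$. Choose regular times $t_i\uparrow T$ with $g(t_i)=g(T-)$ such that each sequence $(T-t_i)^{-1/2}(M(t_i)-p_j)$ converges smoothly to a shrinker $\Sigma_j$. Since the $\Sigma_j$ are tame, there is an $R$ such that each $\Sigma_j$ is transverse to $\partial B(0,R)$, and $\Sigma_j\cap\overline{B(0,R)}$ is connected and has the same genus as $\Sigma_j$. Let $K_i$ be the region
\[
   K(t_i)\cup\bigcup_j\overline{B(p_j,R(T-t_i)^{1/2})},
\]
enlarged very slightly so as to round the corners. For large $i$ the balls are disjoint, and Lemma~\ref{ball-lemma} gives
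\begin{equation}\label{enlarged}
   \genus(\partial K_i)\le g(T-)-\sum_j\gamma(p_j,T).
\end{equation}

Let $K_i(t)$, $t\ge t_i$, be the level set flow with $K_i(t_i)=K_i$. It contains $K(t)$. On the other hand, any subsequential Hausdorff limit of the spacetime tracks of the $K_i(\cdot)$ is a weak set flow on $[T,\infty)$ whose initial set lies in $K(T)$. Such a limit is contained in the track of $K(\cdot)$; see~\cite{HW}. Since all the boundaries stay in a compact set, it follows for each $t>T$ that $K_i(t)\setminus K(t)$ lies in any given neighborhood of $\partial K(t)$ once $i$ is large.

Choose $t>T$ with $g(t)=g(T+)$ that is a regular time for the outermost flows of $K$ and of all the $K_i$. Write $F=\partial K(t)$ and $F_i=\partial K_i(t)$. For large $i$, the region between $F$ and $F_i$ lies in a tubular neighborhood of $F$. So the nearest point projection $\pi:F_i\to F$ takes the mod~$2$ fundamental class of $F_i$ to that of $F$. Hence
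\[
   \pi^*:H^1(F;\ZZ_2)\to H^1(F_i;\ZZ_2)
\]
preserves the cup product pairing, and therefore is injective. By Theorem~\ref{bk-theorem} applied to $K_i$,
\[
   g(T+)=\genus(F)\le\genus(F_i)\le\genus(\partial K_i).
\]
Combining this with~\eqref{enlarged} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{outer-theorem}]
Since $g$ is decreasing on the regular times, Theorem~\ref{jump-theorem} gives
\[
   g(b-)+\sum_{a<t<b}\ \sum_p\gamma(p,t)\le g(a+)
\]
whenever $0\le a<b$. Taking $a=0$ shows that there are at most $\genus(M)$ nongeneric points. By Lemma~\ref{cost-lemma},
\[
   g(b)+\sum_p\gamma(p,b)\le g(b-).
\]
Finally, if there is no nongeneric point at time $a$, then there is none at nearby times. Theorem~\ref{white-theorem}\eqref{white-monotone}, applied from a nearby regular time $a'\le a$, then gives $g(a+)\le g(a)$. The three inequalities imply~\eqref{main-inequality}.
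\end{proof}

\section{A Localized Version}\label{local-section}

The next theorem is the counterpart of~\cite[Theorem~18]{W26} for arbitrary singularities. By Theorem~\ref{level-theorem}, it applies to level set flow up to time $\Tfat$.

\begin{theorem}\label{local-theorem}
Let $M(\cdot)$ be the flow in Theorem~\ref{main-theorem}. Let $W\subset N$ be an open set whose boundary is smooth and, for each $t\in[a,b]$, is disjoint from $\Sing M(t)$ and transverse to $\Reg M(t)$. Then
\[
   g_W(b)+\sum_{a<t\le b}\ \sum_{p\in W\cap M(t)}\gamma(p,t)\le g_W(a).
\]
\end{theorem}

\begin{proof}
We first show that if $T\in[a,b)$, then
\begin{equation}\label{right}
   g_W(t)\le g_W(T)\qquad\text{for all $t>T$ close to $T$.}
\end{equation}
Choose a compact subsurface $A\subset\Reg M(T)$ of genus $g(T)$ whose interior contains $M(T)\cap\partial W$. For $t>T$ close to $T$, the surface $F=\Reg M(t)$ contains a nearby copy $A'$ of $A$. The boundary of $A'$ is disjoint from $\partial W$, and $A'\cap W$ is diffeomorphic to $A\cap W$ by transversality.

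By Theorem~\ref{main-theorem}, $\genus(F)\le g(T)=\genus(A')$. Thus $H_1(F;\ZZ_2)$ is spanned by the cycles in $A'$ together with the kernel of the intersection form. It follows that every cycle disjoint from the interior of $A'$ lies in that kernel. In particular, each circle of $\partial A'$ does.

Let $\alpha$ be a cycle in $F\cap W$ transverse to $\partial A'$. It crosses each circle of $\partial A'$ an even number of times, and each circle that it meets lies in $W$. Cutting $\alpha$ at the crossings and closing up along arcs of those circles, we write $\alpha$ as the sum of a cycle in $A'\cap W$ and a cycle disjoint from the interior of $A'$. The second cycle contributes nothing to intersection numbers. Hence
\[
  g_W(t)=\genus(A'\cap W)=\genus(A\cap W)\le g_W(T),
\]
which proves~\eqref{right}.

Now let
\[
   f(t)=g_W(t)+\sum_{a<\tau\le t}\ \sum_{p\in W\cap M(\tau)}\gamma(p,\tau).
\]
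Only finitely many terms of the sum are nonzero. Let $T$ be the supremum of the $t\in[a,b]$ with $f(t)\le f(a)$. By Lemma~\ref{cost-lemma}, $f$ is lower semicontinuous from the left, so $f(T)\le f(a)$. By~\eqref{right}, $T=b$.
\end{proof}

\end{document}
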